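# Automorphic orbits versus subgroups and rational subsets in free groups of every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether an automorphism of a free group takes a given element into a given finitely generated subgroup, or into a given rational subset. This solves Problem F39 of Baumslag, Myasnikov and Shpilrain. The problem is PSPACE-complete in each rank at least 3. We also decide potential positivity, primitivity-blocking and translation equivalence in every rank, and show that bases, primitive elements and automorphic orbits form EDT0L languages. These algorithms come from a finite-state description, free of cancellation, of all epimorphisms from a finitely presented group onto a free group.

## 1. Introduction

Let $F_r$ be the free group of rank $r$. Whitehead's algorithm [Whi] decides whether an automorphism takes one given element to another. Problem F39 of [BMS] asks the following.

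> Given $u\in F_r$ and a finitely generated $H\le F_r$, can one decide whether $\varphi(u)\in H$ for some $\varphi\in\operatorname{Aut}(F_r)$?

### Previous results

- Clifford and Goldstein [CG] solved the case in which $u$ is primitive.
- Silva and Weil [SW] solved the case $r=2$, also for rational subsets. In higher rank they treated cyclic subgroups, free factors, and automorphisms for which all but one of the generators have images of bounded length.
- Algorithms for potential positivity, primitivity-blocking and translation equivalence are known in rank 2; see [Lee], [SW] and the survey [Shp], published in June 2026. The survey gives no such algorithm in higher rank, and explicitly lists the last two problems as open.
- Ciobanu, Elder and Ferov [CEF] proved that the bases and primitive elements of $F_2$ form EDT0L languages. In higher rank they obtained context-sensitivity, and asked whether this can be improved to indexed or E(D)T0L.
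- Equations with rational constraints in free groups are solvable in PSPACE [DGH], and their solution sets are EDT0L [CDE]. These results concern arbitrary homomorphisms. They apply to $\operatorname{Aut}(F_2)$ through Nielsen's commutator test, but bases cannot be defined by equations in higher rank; see [CEF].
- Without constraints, the existence of an epimorphism from a finitely presented group onto $F_r$ is decidable [Raz], and was recently placed in PSPACE [Cor]. There it suffices to find an image of large enough rank. This does not suffice in the presence of constraints.

### New results

Rational subsets are given by nondeterministic finite automata, and subgroups by generators. The rank $r\ge 1$ is part of the input unless it is said to be fixed.

**Theorem A.** *Given $u_1,\dots,u_p\in F_r$ and rational subsets $L_1,\dots,L_p$, one can decide in polynomial space whether some $\varphi\in\operatorname{Aut}(F_r)$ satisfies $\varphi(u_i)\in L_i$ for all $i$. Any of these conditions may be replaced by "some conjugate of $\varphi(u_i)$ lies in $L_i$".*

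*For each fixed $r\ge3$ the problem is PSPACE-complete, already for one element and one finitely generated subgroup.*

**Theorem B.** *The following are decidable in polynomial space.*

1. *Given finitely generated $K,H\le F_r$, is $\varphi(K)\le H$ for some automorphism $\varphi$?*
2. *Is $u$ potentially positive, that is, is some $\varphi(u)$ a positive word? This is Problem F34(a) of [BMS].*
3. *Is $v$ $u$-orbit-blocking, that is, a subword of the cyclic reduction of no $\varphi(u)$? For primitive $u$ this is primitivity-blocking.*
4. *Are $u$ and $v$ translation equivalent, that is, do $\varphi(u)$ and $\varphi(v)$ have the same cyclic length for every automorphism $\varphi$?*

A language is *EDT0L* if it is the set of images of a fixed word under a rational set of endomorphisms of a finitely generated free monoid. Tuples are written as reduced words separated by $\#$.

**Theorem C.** *Let $G=\langle x_1,\dots,x_d\mid\mathcal R\rangle$ be finitely presented. The set of tuples $(f(x_1),\dots,f(x_d))$, where $f$ ranges over the epimorphisms $G\to F_r$, is effectively EDT0L. The existence of an epimorphism with each $f(x_i)$ in a given rational subset is decidable in polynomial space.*

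*The set of bases of $F_r$, the set of primitive elements, and every $\operatorname{Aut}(F_r)$-orbit are effectively EDT0L.*

The last statement answers the question of [CEF].

### Method

The starting point is Ascari's *fine property* [Asc, Theorems 2 and 5]. The Whitehead automorphism obtained from Stallings folding can be chosen to act on the core graph of a free factor only by collapsing edges. It therefore lengthens nothing carried by that graph. Using an idea from [CG], Ascari turns a search through $\operatorname{Aut}(F_r)$ into reachability in a finite graph [Asc, §6].

Lemma 3 below is this principle for $\pi_1$-surjective maps of graphs, read in the expanding direction. It is not enough by itself, because forming $\varphi(u)$ can involve unbounded cancellation. We record that cancellation as relators, and show that the factorization can be organized so that the relators stay short.

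For this we adapt Jeż's pair and block compression [Jez], in the spirit of [DJP] and [CDE]. There are two additions. After each compression we lift to a covering space, which restores surjectivity and bounds the size of the graph. Blocks then produce coprimality conditions, which we handle by a finite-state Euclidean algorithm.

## 2. Conventions and the main theorem

### Graphs

Graphs are finite, except for covering spaces. Oriented edges come in pairs $e\ne\bar e$, and a pair counts as one edge. Paths are edge paths and may be empty.

A *map* $h:\Gamma\to\Gamma'$ sends vertices to vertices and edges to paths, respecting endpoints and reversal. It acts on paths by concatenation, **without reduction**. Equalities between maps are literal. A map is:

- *tight* if every $h(e)$ is reduced;
- *strict* if every $h(e)$ is reduced and nonempty;
- *full* if its image contains every vertex and edge;
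- *epic* if both graphs are connected and it is surjective on $\pi_1$.

**Lifting.** If $\Gamma$ is connected, any map $g:\Gamma\to Z$ factors as a full epic map $\Gamma\to Y$ followed by an immersion $Y\to Z$ taking edges to edges. To see this, lift $g$ to the covering corresponding to $g_*\pi_1\Gamma$, and let $Y$ be the image of the lift.

**Coarsening.** Let $g:\Gamma\to Y$ be tight and full, with $\Gamma$ connected. Mark a set $W$ of vertices of $Y$ containing the images of all vertices of $\Gamma$. Every unmarked vertex is interior to a reduced path, so has valence at least 2.

Suppress the unmarked vertices of valence 2. The result is the *coarsening* $\hat Y$, whose edges are *arcs* of $Y$. An Euler characteristic count gives
$$\#\text{edges}(\hat Y)\le 2|W|+3\operatorname{rk}\pi_1Y.\tag{1}$$

Let $\iota:\hat Y\to Y$ be the subdivision map. Every reduced path between marked vertices is the image under $\iota$ of a unique reduced path. Thus $g=\iota\hat g$ with $\hat g$ tight and full, and every arc is a subpath of some $g(e)$.

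Collapsing all but one edge of each arc gives a homotopy equivalence $\operatorname{col}:Y\to\hat Y$ with $\operatorname{col}\circ\,\iota=\mathrm{id}$.

### Automata

Our alphabets have a fixed-point-free involution. A *substitution* is a homomorphism of free monoids that respects the involution. A map of graphs gives a substitution on oriented edges.

A *substitution automaton* is a finite directed graph with an alphabet at each state and a substitution on each transition. The initial states share one alphabet, as do the final states. It accepts the composites along paths from initial to final states.

An automaton depending on an input is *small* if:

- its states and transitions, including their alphabets and substitutions, are strings of polynomial length;
- its transitions, initial states and final states can be recognized in polynomial space.

A small automaton is computable. By Savitch's theorem, its non-emptiness is decidable in polynomial space.

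**Lemma 1 (filtering).** *Suppose an automaton accepts a set $\mathcal S$ of substitutions $C^*\to C'^*$. Let $\mu:C'^*\to\mathsf M$ be a homomorphism to a finite monoid, and let $\Omega\subseteq \mathsf M^C$. Then $\{h\in\mathcal S:\mu h|_C\in\Omega\}$ is accepted by an automaton. Smallness is preserved if elements of $\mathsf M$ have polynomial size, and multiplication and membership in $\Omega$ are computable in polynomial space.*

*Proof.* Decorate each state with a function $\lambda$ from its alphabet to $\mathsf M$, extended multiplicatively. Allow a transition $h$ from decoration $\lambda$ to decoration $\lambda'$ exactly when $\lambda=\lambda'h$. Require $\lambda\in\Omega$ at initial states and $\lambda=\mu$ at final states. ∎

Taking Boolean transition matrices for $\mathsf M$, we may require the image of each letter to lie in a given regular language.

**Theorem 2.** *Let $\Delta$ be a connected graph, $\mathcal R$ a finite list of closed paths in $\Delta$, and $R$ the rose with $r$ petals. Let $\mathcal E$ be the set of tight epic maps $\Delta\to R$ that send every member of $\mathcal R$ to a null-homotopic path. Then $\mathcal E$ is accepted by a small automaton.*

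The proof occupies Sections 3–5.

## 3. Fine factorizations

A *stage* $(\Gamma,\rho)$ is a connected graph with a tuple $\rho=(\rho_1,\dots,\rho_m)$ of closed paths. Its *size* is the larger of the number of edges and the total length $|\rho|$.

A *morphism* $(\Gamma,\rho)\to(\Gamma',\rho')$ is an epic map $h$ such that each $h(\rho_j)$ is freely homotopic to $\rho'_j$. Morphisms compose. The set $\mathcal E$ consists of the tight morphisms $(\Delta,\mathcal R)\to(R,\mathbf 1)$, where $\mathbf 1$ is a tuple of empty paths.

A morphism is *short* if the image of each edge crosses each edge at most twice.

**Lemma 3.** *Let $h:(\Gamma,\rho)\to(\Gamma',\rho')$ be a strict morphism between stages of size at most $S$, where $S\ge1$. Suppose $|h(\rho)|\le S$. Then $h$ is a composite of short morphisms between stages of size at most $7S$.*

*Proof.* Subdivide $\Gamma$ to a graph $Y_0$ on which $h$ takes edges to edges. By [Sta], this map factors as
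$$Y_0\xrightarrow{\theta_0}Y_1\longrightarrow\cdots\xrightarrow{\theta_{T-1}}Y_T\xrightarrow{\ \beta\ }\Gamma',$$
where each $\theta_t$ folds one pair of edges and $\beta$ is an immersion. Since $\beta$ is epic, it is an embedding.

The induced map $g_t:\Gamma\to Y_t$ is full and epic. It is tight, because its composite with $Y_t\to\Gamma'$ is $h$. Mark the images of the vertices of $\Gamma$, and let $\Gamma_t$ be the coarsening. By (1), it has at most $2(S+1)+3S\le7S$ edges. Note that $\Gamma_0=\Gamma$ and $\hat g_0=\mathrm{id}$.

Define epic maps
$$h_t=\operatorname{col}_{t+1}\theta_t\,\iota_t\quad(t<T),\qquad h_T=\beta\iota_T.$$
Then
$$h_t\hat g_t=\operatorname{col}_{t+1}g_{t+1}=\hat g_{t+1}\quad (t<T),\qquad h_T\hat g_T=h.$$
Hence $h=h_T\cdots h_0$.

An arc crosses each edge at most once, so its image under one fold crosses each edge at most twice. Every $h_t$ is therefore short. Finally, equip $\Gamma_t$ with the tuple $\hat g_t(\rho)$, whose length is at most $|g_t(\rho)|=|h(\rho)|\le S$. ∎

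## 4. Winding around circles

### An arithmetic lemma

Fix an alphabet containing letters $e_1,\dots,e_d,\zeta_1,\dots,\zeta_d$ from distinct inverse pairs. For $k\in\mathbb N^d$, where $0\in\mathbb N$, let $\omega_k$ be the substitution $e_i\mapsto\zeta_i^{k_i}e_i$ fixing all other inverse pairs. An integer vector is *primitive* if the gcd of its entries is 1.

**Lemma 4.** *Let $\alpha,\beta$ be vector-valued affine maps on $\mathbb Z^d$ with integer coefficients. The set*
$$\{\omega_k: k\in\mathbb N^d,\ \alpha(k)=0,\ \beta(k)\text{ is primitive}\}$$
*is accepted by a small automaton.*

*Proof.* Add a coordinate $k_0$, with two auxiliary letters, to make $\alpha$ and $\beta$ linear. We can impose $k_0=1$ afterwards by Lemma 1 and discard those letters. After renaming $d$, it suffices to treat
$$P=\{k\in\mathbb N^d: Mk\in V,\ Mk\text{ is primitive}\},$$
where $M$ is an integer matrix and $V$ is a coordinate subspace.

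We use the following observation. Let $B$ be an integer matrix with independent columns, and let $\kappa(B)$ be the absolute value of a chosen nonzero maximal minor. By Cramer's rule, $B^\sharp B=\kappa(B)I$ for some integer matrix $B^\sharp$. Hence
$$\gcd(Bz)\mid\kappa(B)\quad\text{for every primitive }z.\tag{2}$$

**Step 1.** *For each $k\in P$ there are an integer matrix $B$ with independent columns in $V$, an integer $g\ge1$, a primitive positive vector $z$, and a real matrix $U\ge0$, such that*
$$k=Uz,\qquad gMU=B.\tag{3}$$
*The bit sizes of $B$ and $g$ are bounded by a polynomial in that of $M$.*

Put $y=Mk$. Decomposing the polyhedron $\{x\ge0:Mx=y\}$ gives
$$k=\sum_I\lambda_Iv_I+k^0.$$
Here the sum is a convex combination of vertices, $k^0\ge0$, and $Mk^0=0$. Each vertex $v_I$ is supported on a set $I$ of independent columns of $M$.

Intersect $V$ with the cones spanned by these sets of columns. The result is a pointed cone containing $y$. It is defined by inequalities each of polynomial bit size, so its extreme rays have integer generators of polynomial bit size. These are standard facts about polyhedra [Sch, Chapters 7, 8 and 10].

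By Carathéodory's theorem, $y$ is a positive combination of independent such generators. Take these as the columns of $B$. The coefficients are rational, so rescaling gives $gy=Bz$ with $z$ primitive and positive. Since $y$ is primitive, $g$ is an integer. By (2), $g\mid\kappa(B)$.

For each $I$, choose $U_I\ge0$, supported on the rows in $I$, with $gMU_I=B$. Then $MU_Iz=y$, so $U_Iz=v_I$ by independence. Obtain $U$ from $\sum\lambda_IU_I$ by adding $k^0/z_1$ to the first column. This proves (3).

**Step 2: the automaton.** Fix any pair $(B,g)$ within the size bound, with the columns of $B$ independent and in $V$. Introduce letters $\zeta_{ij}$, where $j$ indexes the columns of $B$. For nonnegative integer vectors $x,z$, let $\omega_{x,z}$ extend $\omega_x$ by $\zeta_{ij}\mapsto\zeta_i^{z_j}$.

The working states are the integer matrices $Q$ of the same shape as $B$ with
$$\|Q\|\le\|B\|+2dg\|M\|,\tag{4}$$
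where $\|\cdot\|$ is the largest absolute value of an entry. An initial transition, labelled by the inclusion of alphabets, leads to $Q=B$. The other transitions are:

- **(E)** For $j\ne l$, add column $j$ of $Q$ to column $l$. Substitute $\zeta_{ij}\mapsto\zeta_{ij}\zeta_{il}$ for all $i$.
- **(S)** Subtract $g$ times column $i$ of $M$ from column $j$ of $Q$. Substitute $e_i\mapsto\zeta_{ij}e_i$.
- **(F)** If column $j$ of $Q$ is zero, go to the final state by $\omega_{0,\epsilon_j}$, where $\epsilon_j$ is the $j$th unit vector.

Every path from $Q$ to the final state has label $\omega_{x,z}$, with $z$ primitive and $gMx=Qz$. This holds for (F). Prepending (E) replaces $z_j$ by $z_j+z_l$, and prepending (S) replaces $x_i$ by $x_i+z_j$. Both preserve the assertion.

Thus each accepted $\omega_k$ has $Mk\in V$ and, by (2), $\gcd(Mk)\mid\kappa(B)$. Use Lemma 1, counting modulo $\kappa(B)$, to require $\gcd(Mk,\kappa(B))=1$. Now only elements of $P$ are accepted.

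**Step 3: every $k\in P$ is accepted for some $(B,g)$.** Start with the data (3). We maintain a matrix $U\ge0$ and a primitive $z\ge0$ such that $Q=gMU$ and $x=Uz$ is integral.

Move (S) subtracts 1 from $U_{ij}$. Move (E) adds column $j$ of $U$ to column $l$, and replaces $z_j$ by $z_j-z_l$. At all times, the substitutions made so far, followed by $\omega_{x,z}$, compose to $\omega_k$.

First use (S) to follow $U-\lfloor\tau U\rfloor$ as $\tau$ increases from 0 to 1, changing one entry at a time. Every intermediate matrix is $(1-\tau)U+E$ with the entries of $E$ in $[0,1]$. Hence $Q=(1-\tau)B+gME$ satisfies (4). At the end, all entries of the current matrix $U$ lie in $[0,1)$.

While there are $j\ne l$ with $z_j\ge z_l>0$, apply (E), and then use (S) to return the entries of $U$ to $[0,1)$. They stay in $[0,2)$ throughout, so (4) holds. This Euclidean algorithm ends with $z=\epsilon_j$ for some $j$. Column $j$ of $U$ is then the integer vector $x$, so it is zero, and (F) applies.

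The union of these automata over all $(B,g)$ is small. ∎

### Winding morphisms

Let $(\Gamma,\rho)$ and $(\Gamma',\rho')$ be stages. Given disjoint subgraphs $\Lambda_j\subseteq\Gamma$, a *run* of a closed path is a maximal nonempty cyclic subpath inside one $\Lambda_j$. A nonempty closed path lying wholly in one $\Lambda_j$ counts as one run.

A *winding datum* consists of the following.

1. Disjoint connected subgraphs $\Lambda_1,\dots,\Lambda_s\subseteq\Gamma$, and disjoint subgraphs $C_1,\dots,C_s\subseteq\Gamma'$. Each $C_j$ is a segment or a circle.
2. A map on vertices that sends each $\Lambda_j$ into $C_j$ and is a bijection between the remaining vertices, together with a compatible bijection between the edges outside $\bigcup\Lambda_j$ and those outside $\bigcup C_j$.
3. For each run $\sigma$ of $\rho$ in $\Lambda_j$, a path $\sigma^*$ in $C_j$ between the images of its endpoints. Replacing each run $\sigma$ by $\sigma^*$, and each other edge by its image, must turn $\rho$ into $\rho'$, up to cyclic rotation of each path.

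A *winding morphism* for this datum is a tight map $w$ extending item 2 such that:

- $w$ restricts to an epic map $\Lambda_j\to C_j$ for each $j$;
- $w(\sigma)$ is homotopic to $\sigma^*$ relative to its endpoints, for each run $\sigma$.

Such a map is indeed a morphism. The condition on $\rho$ follows from item 3. To see that $w$ is epic, take a closed path in $\Gamma'$ and lift its edges outside $\bigcup C_j$. Each gap can be filled in the required homotopy class, because $\Lambda_j$ is connected and $\Lambda_j\to C_j$ is epic.

**Lemma 5.** *The winding morphisms for a given datum are accepted by a small automaton.*

*Proof.* If $C_j$ is a segment, then $w|_{\Lambda_j}$ is determined by the vertex map, and both conditions hold automatically there.

Suppose $C_j$ is a circle. Orient each edge $e$ of $\Lambda_j$ and choose the direction in which $w(e)$ travels. We take the union over all these choices. Then
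$$w(e)=\gamma_e^{k_e}\eta_e,\qquad k_e\in\mathbb N,$$
where $\gamma_e$ goes once around $C_j$ in that direction, and $\eta_e$ is the shortest path in that direction with the required endpoints.

The signed length of the image of any fixed path is affine in $(k_e)$. So each condition on a run is an affine equation. The restriction to $\Lambda_j$ is epic exactly when the degrees of the images of a basis of $\pi_1\Lambda_j$ form a primitive vector. These degrees are also integer affine functions of $(k_e)$. All coefficients have polynomial size.

Different circles involve disjoint sets of parameters. Apply the automata of Lemma 4 in succession, one for each circle. Finish with the substitution $\zeta_e\mapsto\gamma_e$, $e\mapsto\eta_e$, which also sends all remaining edges to their prescribed images. ∎

## 5. Keeping the relators short

We first reduce Theorem 2 to relators of length three. Discard empty relators. For a relator $e_1\cdots e_l$ based at $v$, add a loop $o$ at $v$ with relator $ooo$. For $0<i<l$, add an edge $d_i$ from $v$ to the end of $e_i$, and put $d_0=d_l=o$. Replace the relator by the triangles $d_{i-1}e_i\bar d_i$.

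Restriction to the old edges is a bijection from the new set $\mathcal E$ to the old one, and it is realized by one extra initial transition. Adding a loop $o$ with relator $ooo$ if necessary, we may assume that $\mathcal R$ consists of $m\ge1$ triangles.

Put
$$N=6\bigl(\#\text{vertices}(\Delta)+\#\text{edges}(\Delta)+m+r\bigr),\qquad D=3m+12mN^2.$$
Call a morphism *admissible* if it is a composite of short morphisms and winding morphisms between stages of size at most $140D$.

A *configuration* is a tight, full, epic map $f:\Delta\to\Gamma$ together with, for each relator $e_1e_2e_3$, literal factorizations
$$f(e_i)=p_i\,q_i\,\bar p_{i+1}\qquad(i\bmod 3).\tag{5}$$
The closed path $q_1q_2q_3$ is freely homotopic to $f(e_1e_2e_3)$. These closed paths form a tuple $\rho$, and $f$ is a morphism $(\Delta,\mathcal R)\to(\Gamma,\rho)$.

The *defect* of the configuration is $|\rho|$. Its *weight* is $\sum_e|f(e)|$.

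To *coarsen a configuration*, mark the images of the vertices of $\Delta$ and the terminal vertices of all the paths $p_i$. The factorizations (5) pass to the coarsening, and neither defect nor weight increases. Since $f$ is epic, (1) shows that the coarsening has at most $N$ edges.

**Proposition 6.** *If a configuration $f:\Delta\to\Gamma$ has defect at most $D$, and $\Gamma$ has at most $N$ edges, then $f:(\Delta,\mathcal R)\to(\Gamma,\rho)$ is admissible.*

*Proof.* We use induction on the weight. If all $|f(e)|\le1$, then $f$ is short. Assume otherwise, and let $\delta$ be the defect.

**Step 1: choose a pair.** The $3m$ paths $q_i$ contain at least $\delta-3m$ occurrences of two-edge subpaths. Up to reversal, $\Gamma$ has at most $2N^2$ reduced two-edge paths. We can therefore choose a two-edge subpath $ab$ of some $f(e)$ such that the number $\nu$ of occurrences of $ab$ or $\bar b\bar a$ in the paths $q_i$ satisfies
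$$\nu\ge\frac{\delta-3m}{2N^2}.\tag{6}$$
If $\delta\le3m$, any two-edge subpath of any $f(e)$ will do.

**Step 2: compress and lift.** Cut a reduced path between every two consecutive edges, except where it reads $ab$ or $\bar b\bar a$. Call the resulting subpaths its *pieces*. This rule commutes with reversal.

If $a\ne b$, occurrences of $ab$ and $\bar b\bar a$ cannot overlap, so pieces have length at most 2. If $a=b$, then $a$ is a loop, and each piece is a nonzero power of $a$ or a single other edge.

Let $Z$ have the vertices of $\Gamma$ and one oriented edge for each distinct piece of the paths $f(e)$, where $e$ ranges over oriented edges. Reading pieces as edges gives a tight map $\Delta\to Z$. Apply the lifting construction to obtain
$$f=hf',\qquad \Delta\xrightarrow{f'}Y\xrightarrow{h}\Gamma.$$
Here $f'$ is tight, full and epic, and $h$ sends each edge to a piece. The map $h$ is epic because $f$ is. The weight of $f'$ is strictly smaller than that of $f$.

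**Step 3: bound the new defect.** Fix a relator. Write $p_i=p_i^-t_i$, where $t_i$ is the last piece of $p_i$. Both factors are empty if $p_i$ is empty.

The path $p_i$ is a prefix of both $f(e_i)$ and $f(\bar e_{i-1})$. Whether a cut is made depends only on the two adjacent edges. Hence the pieces of $p_i^-$ are initial pieces of both paths.

The paths $f'(e_i)$ and $f'(\bar e_{i-1})$ start at the same vertex. By uniqueness of lifts, these pieces give a common prefix $p_i'$. Thus
$$f'(e_i)=p_i'\,q_i'\,\overline{p'_{i+1}},\qquad h(q_i')=t_i\,q_i\,\bar t_{i+1}.\tag{7}$$
This makes $f'$ a configuration, with tuple $\rho'$, and makes $h:(Y,\rho')\to(\Gamma,\rho)$ a morphism.

The length of $q_i'$ is the number of pieces of $t_iq_i\bar t_{i+1}$. This exceeds the number of pieces of $q_i$ by at most 2. By (6),
$$|\rho'|\le\delta-\nu+6m\le\delta-\frac{\delta-3m}{2N^2}+6m\le D.$$
For the last inequality, the expression is increasing in $\delta$ and equals $D$ at $\delta=D$.

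Coarsen this configuration, writing $f'=\iota\hat f'$ with $\iota:\hat Y\to Y$. By induction, $\hat f'$ is admissible. It remains to prove that $h\iota$ is admissible. This map is strict, since every arc is a subpath of some $f'(e)$ and $hf'=f$ is tight.

**Step 4: the case $a\ne b$.** Every $t_i$ has length at most 2, so (7) gives $|h(\rho')|\le D+12m\le2D$. Apply Lemma 3 with $S=2D$.

**Step 5: the case $a=b$.** Let $\Gamma_1$ be the coarsening of $Y$ in which all vertices of $\rho'$ are marked as well. It has at most $N+2D\le3D$ edges, and every edge of $\rho'$ remains an edge of $\Gamma_1$.

The map $h\iota$ factors as a subdivision $\hat Y\to\Gamma_1$, which is short, followed by a strict morphism
$$h_1:(\Gamma_1,\rho')\to(\Gamma,\rho).$$

Let $\Lambda_1,\dots,\Lambda_s$ be the components of the subgraph formed by the edges that $h_1$ sends to powers of $a$. Apply the lifting construction to the map from $\Lambda_j$ to the circle $a$. We obtain a tight, full, epic map $\Lambda_j\to C_j$, where $C_j$ immerses in that circle. Thus $C_j$ is a segment or a circle.

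Form $Y_2$ from $\Gamma_1$ by replacing each $\Lambda_j$ with $C_j$, reattaching the other edges through these maps. Then $h_1$ factors as
$$\Gamma_1\xrightarrow{w}Y_2\xrightarrow{h_2}\Gamma.$$
The map $w$ is tight and full. It is epic by the argument given for winding morphisms.

For each run $\sigma$ of $\rho'$, let $\sigma^*$ be the reduced form of $w(\sigma)$. Its length is the absolute value of the exponent sum of $a$ in $h_1(\sigma)$. We claim that
$$\sum_\sigma|\sigma^*|\le\delta.\tag{8}$$

By (7), a member of $\rho'$ maps to
$$t_1q_1\bar t_2\;\,t_2q_2\bar t_3\;\,t_3q_3\bar t_1.$$
Suppose $t_i$ is a nonzero power of $a$. Then $\bar t_i$ lies in the image of the last edge of $q'_{i-1}$, and $t_i$ lies in the image of the first edge of $q'_i$. These two edges are cyclically consecutive, and both map to powers of $a$. They belong to the same run, so the contributions of $\bar t_i$ and $t_i$ to its exponent sum cancel. Only letters of the paths $q_i$ remain, which proves (8).

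Let $\rho''$ be obtained from $w(\rho')$ by replacing each $w(\sigma)$ with $\sigma^*$. By (8), $|\rho''|\le2D$. The map $h_2$ sends each edge of $\rho''$ to a single edge, so also $|h_2(\rho'')|\le2D$.

Coarsen $Y_2$ to $\Gamma_2$, marking the images of the vertices of $\Gamma_1$ and all vertices of $\rho''$. By (1), $\Gamma_2$ has at most $2(5D+1)+9D\le20D$ edges. We have now factored $h_1$ as
$$(\Gamma_1,\rho')\longrightarrow(\Gamma_2,\rho'')\longrightarrow(\Gamma,\rho).$$

The first map is a winding morphism by construction. The second is a morphism because $h_1$ is. It is strict, since each arc is either an old edge outside $\bigcup\Lambda_j$ or a reduced path in some $C_j$. Lemma 3 applies to it with $S=20D$. Hence $h\iota$ is admissible. ∎

### Proof of Theorem 2

Take as states all stages with $m$ closed paths and size at most $140D$, with vertices and edges numbered consecutively. Add a transition for each short morphism. For each winding datum between two such stages, insert a separate copy of the automaton of Lemma 5. The initial state is $(\Delta,\mathcal R)$ and the final state is $(R,\mathbf 1)$.

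This automaton is small. The number $D$ is polynomial in the input size. Whether a map is epic is checked by Stallings folding, and free homotopy is checked by cyclic reduction. The conditions defining a winding datum are checked directly.

Every accepted substitution comes from a morphism $(\Delta,\mathcal R)\to(R,\mathbf 1)$. Use Lemma 1 to require that all edge images be reduced. Then every accepted substitution belongs to $\mathcal E$.

Conversely, let $f\in\mathcal E$. It is full because it is epic. Three reduced words with trivial product have the form $p_1\bar p_2$, $p_2\bar p_3$, $p_3\bar p_1$. Thus $f$ is a configuration of defect zero, and Proposition 6 shows that it is accepted. ∎

## 6. Applications

By Benois' theorem [Ben], the reduced words representing a rational subset of $F_r$ form a regular language. The usual saturation construction gives an automaton for it in polynomial time. So Lemma 1 lets us add rational constraints on the edges in Theorem 2, keeping the automaton small.

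### Proof of Theorem C and the upper bound in Theorem A

For $G=\langle x_1,\dots,x_d\mid\mathcal R\rangle$, let $\Delta$ be the rose on the $x_i$. Then $\mathcal E$ is the set of epimorphisms $G\to F_r$. Take the disjoint union of the alphabets of the automaton, identifying those of the initial states and those of the final states, and add $\#$. Extend each substitution by the identity to an endomorphism of the resulting free monoid. Applying the accepted composites to $x_1\#\cdots\#x_d$ gives the EDT0L description. Non-emptiness under rational constraints is in PSPACE.

Now take
$$G=\langle x_1,\dots,x_r,y_1,\dots,y_p\mid y_i=u_i(x_1,\dots,x_r)\rangle.$$
Since $F_r$ is Hopfian, the epimorphisms $f:G\to F_r$ correspond exactly to the automorphisms $\varphi$ of $F_r$, and $f(y_i)$ is the reduced form of $\varphi(u_i)$. Starting from the word $x_1\#\cdots\#x_r$, $x_1$ or $y_1$ gives, respectively, the bases, the primitive elements, or the orbit of $u_1$. Imposing $f(y_i)\in L_i$ gives the algorithm of Theorem A.

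For a condition up to conjugacy, add to $\Delta$ a new vertex, an edge $s_i$ from the old vertex to it, and a loop $y_i'$ at it. Add the relator $\bar s_iy_is_i\overline{y_i'}$. The value $f(s_i)$ is arbitrary, so $f(y_i')$ ranges over all conjugates of $\varphi(u_i)$. The image of $\pi_1\Delta$ is unchanged, because the new loop $s_iy_i'\bar s_i$ has the same image in $F_r$ as $y_i$. Impose the constraint on $y_i'$. ∎

### Proof of Theorem B

Parts 1–3 are instances of Theorem A. For part 1, require each generator of $K$ to map into $H$. For part 2, use the rational set of positive words. For part 3, $v$ is $u$-orbit-blocking exactly when the orbit of $u$ misses the regular set of cyclically reduced words containing $v$.

For part 4, use the conjugacy construction with $u_1=u$ and $u_2=v$, and require $f(y_1')$ and $f(y_2')$ to be cyclically reduced. We must decide whether $|f(y_1')|=|f(y_2')|$ for every accepted $f$.

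To a path from an initial state, with label $h$, associate the difference between the letter-count vectors of $h(y_1')$ and $h(y_2')$. Let $V_s(t)$ be the rational span of these vectors over paths of length at most $t$ ending at the state $s$.

Transitions act linearly on the vectors. Hence, once a step from $t$ to $t+1$ enlarges none of the spaces, they are all stable. This happens by the time $t$ reaches the sum of the alphabet sizes of all states, which is at most exponential in the input size.

So if the two lengths ever differ, they differ along an accepting path of at most exponential length. The difference is then at most doubly exponential. Since $\operatorname{lcm}(1,\dots,q)$ grows exponentially in $q$, the difference is nonzero modulo some integer $q$ with polynomially many bits.

For each such $q$, use Lemma 1 to require $|f(y_1')|\not\equiv|f(y_2')|\pmod q$, and test non-emptiness. This takes polynomial space. ∎

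### The lower bound in Theorem A

Birget, Margolis, Meakin and Weil [BMMW] proved that it is PSPACE-complete to decide whether finitely many inverse automata, each with one accepting state, accept a common word. Equivalently, it is PSPACE-complete to decide whether cosets $H_1g_1,\dots,H_kg_k$ of finitely generated subgroups of a free group have a common element. We may assume $k\ge2$.

Let $a,b,c$ be three members of the basis of $F_r$. Sending the $j$th generator of the given free group to $[a^j,b]$ is an embedding. We may therefore assume that all $H_i$ and $g_i$ lie in the commutator subgroup of $F(a,b)$.

By folding, construct a connected folded graph $G_i$ with vertices $\alpha_i,\beta_i$ such that the paths from $\alpha_i$ to $\beta_i$ represent exactly $H_ig_i$. Join $\beta_i$ to $\alpha_{i+1}$ by an edge labelled $c$, with indices modulo $k$. The resulting graph is folded. Let $H$ be the subgroup it represents at $\alpha_1$. This construction takes polynomial time.

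We claim that the cosets meet if and only if some automorphism takes $c^k$ into $H$.

If $x$ lies in every coset, the automorphism $c\mapsto xc$ takes $c^k$ into $H$.

Conversely, suppose $p^k\in H$ with $p$ primitive. The group $H$ is generated by conjugates of the $H_i$ and by $g_1c\cdots g_kc$. Hence $p$ has exponent sum zero in every generator other than $c$. Being primitive, it has exponent sum $\pm1$ in $c$. Inverting if necessary, assume the sum is $1$.

Let $p_0$ be the cyclic reduction of $p$. Then $p_0^k$ labels a closed path in the graph. Some positive occurrence of $c$ in $p_0$ has another positive occurrence, possibly itself, as its cyclic successor among the letters $c^{\pm1}$. Otherwise the exponent sum would be at most zero.

Thus the periodic word $p_0p_0\cdots$ contains $cxc$ with $x\in F(a,b)$. Each period advances the index of $G_i$ by one. So this same word $x$ is read from $\alpha_i$ to $\beta_i$ for every $i$, and it lies in all the cosets. ∎
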